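\documentclass{amsart}
\usepackage{amssymb,tikz}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\tb{\operatorname{tb}}
\def\rot{\operatorname{rot}}
\def\lk{\operatorname{lk}}
\def\Wh{\mathit{Wh}}
\def\R{\mathbb R}
\def\dfn#1{{\em #1}}

\begin{document}

\title{On contact surgery and the classical invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the classical invariants of a Legendrian knot in the standard $S^3$ do not determine the result of $+1$-contact surgery, or even whether it is tight. This happens for every Thurston--Bennequin invariant and rotation number. We also show that Etnyre's theorem on stabilizations of one sign is optimal. Our method also gives a closed tight contact manifold with an overtwisted Legendrian surgery, which conflicts with a theorem of Wand.
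\end{abstract}

\maketitle

\section{Introduction}

This note asks how much of a Legendrian knot $L\subset (M,\xi)$ is remembered by the contact manifold $M_+(L)$ obtained from it by $+1$-contact surgery. Let $S_\pm$ denote stabilization. Etnyre \cite[Theorem~1]{Et} proved that $M_+(L_0)$ and $M_+(L_1)$ are contactomorphic whenever $L_0$ and $L_1$ become isotopic after stabilizations of a single sign. He asked whether that hypothesis is needed \cite[Question~13]{Et}:
\begin{center}
{\em Is $+1$-contact surgery determined by the knot type, $\tb$ and $\rot$?}
\end{center}
For knots in the standard contact $S^3$, later work was consistent with a positive answer. Etnyre's theorem extends to larger coefficients \cite{LS2,Co1}. The Heegaard Floer invariant of $S^3_+(L)$ is governed by the classical invariants of $L$ \cite{Go,MT}, and the contact homology of $S^3_+(L)$ vanishes unless $\tb(L)=-1$ \cite{ALZ}. By contrast, such invariants do distinguish negative surgeries on knots with the same classical invariants \cite{BEE,WZ}. Our main theorem says that the answer is no, whatever the values of $\tb$ and $\rot$.

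\begin{thm}\label{main}
Let $t$ and $r$ be integers with $t+r$ odd, and let $n\geq1$. There are smoothly isotopic Legendrian knots $L_0,L_1,\ldots,L_n$ in the standard contact $S^3$, all with $\tb=t$ and $\rot=r$, such that $S^3_+(L_0)$ is overtwisted, while $S^3_+(L_1),\ldots,S^3_+(L_n)$ are tight and pairwise non-contactomorphic.
\end{thm}

Every Legendrian knot in $S^3$ has $\tb+\rot$ odd, so no values are missing. One might still hope to allow a few stabilizations of the other sign in Etnyre's theorem. Not even one can be allowed.

\begin{thm}\label{sharp}
For every $n$ there are Legendrian knots $L_1,\ldots,L_n$ in the standard contact $S^3$ such that the knots $S_+S_-(L_i)$ are all Legendrian isotopic, while the manifolds $S^3_+(L_i)$ are tight and pairwise non-contactomorphic. Thus, for integers $a,b\geq 0$, the implication
\[S_+^aS_-^b(L)\text{ is isotopic to }S_+^aS_-^b(L')\ \Longrightarrow\ M_+(L)\cong M_+(L')\]
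holds for all Legendrian knots if and only if $ab=0$.
\end{thm}

Conway \cite{Co2} asked whether a positive contact surgery on a knot in the standard $S^3$ is tight only when its Heegaard Floer invariant is non-zero. Theorem~\ref{main} answers this too.

\begin{cor}\label{hf}
For all $t,r$ with $t+r$ odd, there is a Legendrian knot $L$ in the standard contact $S^3$ with $\tb=t$ and $\rot=r$ such that $S^3_+(L)$ is tight and has vanishing Heegaard Floer contact invariant.
\end{cor}

Our knots are satellites. For two patterns we show that $+1$-contact surgery turns the solid torus into a Seifert fibered space in which all boundary parallel convex tori have the same slope. If the exterior of the companion behaves in the same way, then the state traversal method of Colin and Honda \cite{Col,H2} shows that the surgered manifold is tight and determines the companion. The same argument has one further consequence.

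\begin{cor}\label{leg}
There is a closed tight contact $3$-manifold containing a Legendrian knot on which Legendrian surgery is overtwisted.
\end{cor}

Honda \cite{H2} found such an example with boundary. For closed manifolds, Corollary~\ref{leg} contradicts the main theorem of Wand \cite{Wa}, and the reader should know this from the outset. In Section~\ref{sec:leg} we list what the corollary depends on and point to a step of \cite{Wa} that we could not verify. Nothing below uses \cite{Wa}.

\section{Convex tori and notation}\label{sec:not}

We assume the theory of convex surfaces as in \cite{EH1,H1}. We write $N(L)$ for a standard neighborhood of $L$, and $C(L)$ for its complement when $L\subset S^3$. After $\pm1$-contact surgery, the core of the surgery torus is the \dfn{dual knot}. It is isotopic to a push-off of $L$, and $\mp1$-contact surgery on it undoes the surgery \cite{DG1}. Characteristic foliations on convex boundaries are adjusted by Giroux flexibility without comment.

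On the boundary of a solid torus the class $q\lambda+p\mu$ has slope $p/q$, so dividing slopes increase as one moves outward. We write $[s,s']$ for the arc of $\R\cup\{\infty\}$ running from $s$ to $s'$ in the increasing direction. For example, $[1,\frac34]$ contains $\infty$ and $0$. Two slopes are \dfn{adjacent} if they intersect once. A \dfn{layer} is a tight $T^2\times[0,1]$ with convex boundary. A slope \dfn{occurs} in a manifold if it is the dividing slope of a boundary parallel convex torus. We use the following facts from \cite{EH1,Gi,H1}.

\smallskip
{\bf (A)} In a layer with inner slope $s$ and outer slope $s'\neq s$, every slope in $[s,s']$ occurs on a torus with two dividing curves. In a tight solid torus with meridian $r$ and boundary slope $s$, exactly the slopes in $(r,s]$ occur. If it has two dividing curves and $s$ is adjacent to $r$, it is a standard neighborhood.

\smallskip
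{\bf (B)} Consider a layer with two dividing curves on each boundary component, in which some slope fails to occur. If its boundary slopes are equal, it is contactomorphic to an invariant neighborhood of a convex torus, and we call it \dfn{trivial}. Attaching a trivial layer to a contact manifold does not change its contactomorphism type.

If the boundary slopes are adjacent, the layer is one of two \dfn{basic slices}, distinguished by a sign. The layers $N(L)\setminus N(S_\pm(L))$ realize the two signs. When a basic slice is cut into basic slices, they all have the same sign. If $s,s',s''$ are pairwise adjacent and $s'\in[s,s'']$, then basic slices $[s,s']$ and $[s',s'']$ of opposite signs have overtwisted union.

\smallskip
{\bf (C)} Suppose one boundary component of a convex annulus is a ruling curve of slope $f$ on a convex torus $T$. A boundary parallel dividing arc there gives a bypass. Such an arc exists if the other boundary component meets the dividing set fewer times; this is the Imbalance Principle. Pushing $T$ across the bypass lowers the number of intersections of its dividing set with $f$. If $T$ has two dividing curves of slope $s$ and moves outward, the new torus has two dividing curves, and its slope is the last one in $[s,f]$ that is adjacent to $s$.

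\smallskip
{\bf (D)} In any trivialization of the contact planes over $N(L)$, a ruling curve on $\partial N(L)$ homologous to $qL$ has rotation number $q\rot(L)$. Suppose a ruling curve and a Legendrian divide of the same slope lie on disjoint boundary parallel tori in a tight solid torus. If the ruling curve meets the dividing set $2k$ times, it is a $k$-fold stabilization of the divide.

\smallskip
Let $\Sigma$ be a disk with two holes. Let $T_1,T_2$ be the inner boundary tori of $\Sigma\times S^1$, and $T_3$ the outer one. On each torus let $h$ be the counterclockwise boundary circle of $\Sigma$ and $f$ the fiber, and give $qh+pf$ the slope $p/q$. We orient $f$ so that dividing slopes increase away from the holes. Curves and annuli isotopic to unions of fibers are \dfn{vertical}.

\smallskip
{\bf (E)} Suppose two of the $T_i$ are convex, and are joined along ruling curves by a vertical convex annulus whose dividing set is $2m>0$ arcs running from one end to the other. Cutting along the annulus and rounding edges gives a convex torus parallel to the third $T_i$. Its dividing set meets the fiber $2m$ times, and the three slopes satisfy $s_3=s_1+s_2-\frac1m$.

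\section{Gluing rigid manifolds}

Let $X$ be a compact connected tight contact manifold whose boundary consists of convex tori with two dividing curves each. A \dfn{collar} of a boundary component $T$ is a layer bounded by $T$ and a convex torus in the interior of $X$. We call $X$ \dfn{rigid along $T$} if every collar of $T$ is contained in a trivial collar of $T$. We call $X$ \dfn{rigid} if this holds for every boundary component. A Legendrian knot $J\subset S^3$ is \dfn{rigid} if $C(J)$ is.

\begin{thm}\label{glue}
Let $X=X_1\cup_T X_2$, where $X_1$ and $X_2$ are rigid along $T$.
\begin{enumerate}
\item $X$ is tight.
\item Every convex torus with two dividing curves that is smoothly isotopic to $T$ cuts $X$ into pieces contactomorphic to $X_1$ and $X_2$.
\item If $X_i$ is rigid along another boundary component, then so is $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Call a convex torus $T'$ \dfn{good} if $X=X_1'\cup E\cup X_2'$, where $E$ is a trivial layer, $T'$ is a boundary parallel torus in the interior of $E$, and there are contactomorphisms $X_i'\cong X_i$ preserving the components of $\partial X$. The torus $T$ is good. We claim that so is every convex torus smoothly isotopic to $T$.

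Any such torus is joined to $T$ by a finite sequence of convex tori in which consecutive terms are disjoint and cobound a product \cite{Col,H2}. To obtain the sequence, cut the isotopy into steps so short that each stays inside one product neighborhood, insert a boundary component of that neighborhood, and perturb all the tori to be convex.

So suppose $T'$ is good and cobounds a product $P$ with the convex torus $T''$, say on the side of $X_1'$. Then $P$ lies in $Z=X_1'\cup E$. By (B), $Z$ is contactomorphic to $X_1$, so it is tight and rigid along $Z\cap X_2'$. The union of $P$ with the part of $E$ between $T'$ and $X_2'$ is a collar in $Z$. It therefore lies in a trivial collar $E'$, which we enlarge slightly so that $T''$ is in its interior. By (B) again, $Z\setminus E'$ is contactomorphic to $X_1$. The decomposition $(Z\setminus E')\cup E'\cup X_2'$ shows that $T''$ is good, and the claim follows.

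An overtwisted disk in $X$ could be moved off $T$ by a smooth ambient isotopy, so it would miss some convex torus isotopic to $T$. It would then lie in $X_i'\cup E\cong X_i$ for some $i$. This proves (1). In the same way, a collar of another boundary component of $X_i$ lies in some $X_i'\cup E\cong X_i$, which proves (3). A good torus with two dividing curves cuts $E$ into two trivial layers, which proves (2).
\end{proof}

\section{Two patterns}

Let $W$ be a standard neighborhood of the zero section $c$ in $J^1S^1$, with meridian $\mu$ and dividing curves in the class $\lambda$. A \dfn{pattern} is a Legendrian knot $P$ in a standard neighborhood. Identifying that neighborhood with $N(J)$ gives the Legendrian satellite $P(J)$ \cite{NT}. Let $B_P$ be the result of $+1$-contact surgery on $P$ in its solid torus. Then
\[S^3_+(P(J))=C(J)\cup B_P.\]
We give two patterns for which $B_P$ is rigid.

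Let $M(r)$ be the Seifert fibered space obtained from $\Sigma\times S^1$ by filling $T_1$ along the slope $\frac12$ and $T_2$ along the slope $r$. The first lemma follows the method of Etnyre and Honda \cite{EH2}.

\begin{lem}\label{thick}
Let $r=p/q\in\{\frac14,\frac27,\frac13\}$. Every tight contact structure on $M(r)$ with convex boundary contains a boundary parallel convex torus $T$ of one of the following types.
\begin{enumerate}
\item[(a)] $T$ has slope $\infty$.
\item[(b)] $T$ has two dividing curves of slope $1$.
\item[(c)] For some odd $m\geq3$ with $pm\equiv-1\pmod q$, the dividing set of $T$ meets the fiber $2m$ times and has slope
\[\sigma_m=\frac12+r-\frac{q-2}{2qm}.\]
A vertical ruling curve on $T$ is Legendrian isotopic to one on the boundary of a standard neighborhood of a Legendrian representative of the singular fiber of order $q$.
\end{enumerate}
If the dividing set of $\partial M(r)$ meets the fiber $2d>0$ times, we may take $m\leq d$ in {\rm (c)}.
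\end{lem}

\begin{proof}
Take standard neighborhoods $N_1,N_2$ of Legendrian representatives of the singular fibers with very negative twisting. Join them by a vertical convex annulus. If it has a boundary parallel dividing arc, thicken the corresponding $N_i$ across the bypass and start again. By (C), the slope of $N_1$ moves to the right along
\[\ldots,\tfrac47,\tfrac35,\tfrac23,1,\infty.\]
The slope of $N_2$ moves through slopes $r+\frac1{qm}$ adjacent to $r$, with decreasing denominators $m$, until it reaches $\frac12$. It then continues to $1$ and $\infty$.

If either slope reaches $\infty$, we stop. There is then a Legendrian fiber of twisting zero, and a boundary parallel convex torus containing it has type (a).

Otherwise we end with an annulus with no boundary parallel arcs. The two slopes then have the same denominator $m$, which is odd. Let $T$ be the torus given by (E). If $m=1$, both slopes are $1$ and $T$ has type (b). If $m\geq3$, the slopes are $\frac12+\frac1{2m}$ and $r+\frac1{qm}$, and $N_2$ is a standard neighborhood. Since $T$ contains a parallel copy of a vertical annulus in $\partial N_2$, it has type (c).

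For the last assertion, first apply the Imbalance Principle to vertical annuli from the $N_i$ to $\partial M(r)$ until both denominators are at most $d$.
\end{proof}

\begin{lem}\label{crit}
Let $r\in\{\frac14,\frac27\}$. A tight contact structure on $M(r)$ with two dividing curves of slope $1$ on the boundary is rigid if the slope $\frac34$ does not occur.
\end{lem}

\begin{proof}
For these $r$ we have $\frac23=\sigma_3\leq\sigma_m<\frac45$, and $m=5$ is not allowed in (c).

Suppose $\frac45$ occurs, on a torus $T'$ with two dividing curves. Lemma~\ref{thick} with $d=5$ gives a torus inside $T'$ of slope $\infty$, $1$ or $\frac23$. In each case (A) shows that $\frac34$ occurs between the two tori. So $\frac45$ does not occur.

Now take any collar, and apply Lemma~\ref{thick} to its complement. If $T$ had type (a) or (c), then $\frac45$ would occur between $T$ and the boundary. So $T$ has type (b), and by (B) it bounds a trivial collar containing the given one.
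\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick,scale=.95]
\draw[dashed,thin] (0,-.8)--(0,1.4) (6,-.8)--(6,1.4);
\draw (0,0)--(6,0);
\draw (0,.5)--(1.8,.5);
\draw (1.8,.5) to[out=180,in=0] (.7,-.5);
\draw (.7,-.5)--(3.7,-.5);
\draw (3.7,-.5) to[out=180,in=0] (2.6,.5);
\draw (2.6,.5)--(4.3,.5) to[out=0,in=180] (5.5,1.1)--(6,1.1);
\draw (0,1.1)--(4.3,1.1) to[out=0,in=180] (5.5,.5)--(6,.5);
\node[left] at (0,0) {$c$};
\node[left] at (0,.8) {$K$};
\begin{scope}[xshift=8cm]
\draw[dashed,thin] (0,-.8)--(0,1.4) (3,-.8)--(3,1.4);
\draw (0,.9) to[out=0,in=180] (2.2,.3);
\draw (0,-.3) to[out=0,in=180] (2.2,.3);
\draw (.8,.3) to[out=0,in=180] (3,.9);
\draw (.8,.3) to[out=0,in=180] (3,-.3);
\node[left] at (0,.3) {$\Wh$};
\end{scope}
\end{tikzpicture}
\caption{Fronts in $W$. The dashed lines are identified in each picture.}
\label{fig}
\end{figure}

The first pattern is the Legendrian Whitehead pattern $\Wh$ of Figure~\ref{fig}, which consists of two oppositely oriented copies of $c$ joined by a clasp. The knot $\Wh(J)$ is the positively clasped, $\tb(J)$-twisted double of $J$. It has $\tb=1$, $\rot=0$, and genus and slice genus one. Let $U$ be the unknot with $\tb=-1$. Then $\Wh(U)$ is the right-handed trefoil.

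\begin{prop}\label{wh}
$B_{\Wh}$ is diffeomorphic to $M(\frac14)$, with $\mu$ of slope $\frac34$, and it is rigid.
\end{prop}

\begin{proof}
Smoothly, $B_{\Wh}$ is the $+2$-filling of one component of the Whitehead link exterior, with the chirality for which $+1$-filling gives the right-handed trefoil exterior. This is a once-punctured torus bundle with monodromy of trace zero \cite{HMW}, and $\mu$ bounds the punctured torus. It is therefore Seifert fibered over the disk with singular fibers of orders $2$ and $4$, and the Seifert fiber $f$ meets $\mu$ four times.

Filling along $\lambda$ gives $\R P^3$, so $f=4\lambda\pm\mu$. Filling along $\lambda+\mu$ gives $+2$-surgery on the right-handed trefoil, whose singular fibers have orders $2,3,4$. So $f=4\lambda+\mu$. Write $B_{\Wh}=M(r)$ with $r\in\{\frac14,\frac34\}$. Then $\mu$ has slope $\frac12+r$, and $\lambda$ has the adjacent integer slope, which is $1$. Since $\mu,\lambda,f$ are in increasing cyclic order, $r=\frac14$.

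Lisca and Stipsicz \cite{LS1} showed that $S^3_+(L)$ is tight if $\tb(L)=2g_s(L)-1>0$, where $g_s$ is the slice genus. So $S^3_+(\Wh(J))$ is tight for every $J$. Taking $J=U$ shows that $B_{\Wh}$ is tight and that $\lambda+\mu$ does not occur in it.

If $\mu$ occurred, $B_{\Wh}$ would thus have a collar that is a basic slice from $\mu$ to $\lambda$. Taking $J=S_\pm(U)$, we can attach to it a basic slice from $\lambda$ to $\lambda+\mu$ of either sign and remain tight. This contradicts (B). Now apply Lemma~\ref{crit}.
\end{proof}

The second pattern is built from the link $K\cup c$ in Figure~\ref{fig}, which is modeled on a contact handle slide \cite{DG2}. Start with the closed $2$-braid with one crossing, placed above $c$. Give its lower strand a zigzag crossing $c$ downward and then a zigzag crossing $c$ upward. The result is $K$.

The $2$-braid is a ruling curve in the class $2\lambda+\mu$ on a copy of $\partial W$, and $K$ is isotopic in $W$ to its $S_+S_-$-stabilization. Measured in the front, $\tb(K)=-1$, $\rot(K)=0$ and $\lk(K,c)=-1$.

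Let $B$ be the result of $-\frac12$-contact surgery on $K\subset W$, that is, of Legendrian surgery on $K$ and a push-off. Let $V$ be the result of Legendrian surgery on $c\subset B$, and let $Q\subset V$ be the dual knot.

\begin{lem}\label{Q}
$V$ is a standard neighborhood with meridian $\mu-3\lambda$. Thus $Q$ is a pattern and $B_Q=B$. With a suitable orientation of $Q$,
\[\tb(Q(J))=\tb(J)+2,\qquad \rot(Q(J))=\rot(J).\]
\end{lem}

\begin{proof}
Do the surgery on $c$ first. It gives a standard neighborhood $V'$ with meridian $\mu-\lambda$. Resolving the self-crossing of $K$ shows that $K$ is smoothly a band sum of a copy of $\lambda$ and the $(-1)$-framed longitude of $c$. The latter bounds a meridian disk of the surgery torus, so $K$ is smoothly a core of $V'$.

Embed $W$ smoothly in $S^3$ as the exterior of an unknot $\eta$ with meridian $\lambda$. The surgery on $c$ is a Rolfsen twist, which adds $\lk(x,c)\lk(y,c)$ to $\lk(x,y)$. After it, $K$ has contact framing $0$ and $\lk(K,\eta)=1$. So $V'\setminus N(K)$ has equal boundary slopes, and it is a trivial layer by (A) and (B). Surgery on $K$ therefore gives a standard neighborhood with meridian $(\mu-\lambda)-2\lambda$.

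The knot $Q$ is isotopic to a push-off of $c$. In $V'$ this push-off has framing $0$, and its linking numbers with $K$ and $\eta$ are $-1$ and $1$. The two Rolfsen twists along $K$ change its framing to $2$ and its winding number to $-1$. We reverse its orientation.

By (D), all ruling curves on $\partial W$, $\partial N(K)$ and $\partial N(c)$ have rotation number zero in the standard trivialization on $W$. In particular the meridians of both surgery tori do, so the trivialization extends over these tori. The extension is the standard trivialization of $V$, and $\rot(Q)=0$. The satellite formulas of \cite{NT} finish the proof.
\end{proof}

These are the classical invariants of the Legendrian Mazur pattern, but we will not need a front for $Q$. Give $W$ the Seifert fibration with fiber $f=2\lambda+\mu$, so that $K$ is a regular fiber. In the coordinates of $M(r)$ the slopes on $\partial W$ are
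\[
\begin{array}{c|cccccc}
\text{class}&\mu&\lambda-\mu&2\lambda-\mu&3\lambda-\mu&\lambda&\lambda+\mu\\ \hline
\text{slope}&1/2&2/3&3/4&4/5&1&0
\end{array}
\]
On $\partial N(K)$ the meridian has slope $0$. The knot $K$ has twisting $-3$ relative to the fibration, so the dividing slope is $\frac13$ and the surgery slope is $\frac27$. Hence $B_Q=M(\frac27)$, and the meridian of $V$ has slope $\frac45$.

\begin{prop}\label{Qrigid}
$B_Q$ is rigid.
\end{prop}

\begin{proof}
Identifying $W$ with $N(U)$ embeds $B_Q$ in a Stein fillable manifold, where its complement is a solid torus with meridian $\lambda+\mu$. So $B_Q$ is tight and the slope $0$ does not occur.

Suppose $\frac34$ occurs, on a torus with two dividing curves. Apply Lemma~\ref{thick} inside this torus, with $d=4$. A torus of type (a) or (b) would force $0$ to occur. So we get a torus $T$ of type (c) with $m=3$, which has two dividing curves of slope $\frac23$. The collar it bounds is a basic slice with relative Euler class $\pm\big((3h+2f)-(h+f)\big)$. Hence the rotation numbers of the vertical ruling curves on its two ends differ by $\pm2$.

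Use the trivialization from the proof of Lemma~\ref{Q}. A vertical ruling curve on $\partial B_Q$ has rotation number $0$, so one on $T$ has rotation number $\pm2$. By (c) and (D), that number is divisible by $7$. This is a contradiction, and Lemma~\ref{crit} applies.
\end{proof}

Unlike $\Wh$, the pattern $Q$ detects stabilized companions.

\begin{prop}\label{ot}
$S^3_+(Q(S_\pm(J)))$ is overtwisted for every Legendrian knot $J$.
\end{prop}

\begin{proof}
The manifold contains $B\cup E$, where $E=N(J)\setminus N(S_\pm(J))$. This is a basic slice from $\lambda$ to $\lambda+(\mu-3\lambda)$, so its slopes are $[1,\frac34]$. We show that $B\cup E$, which is a surgery on $K\subset W\cup E$, is overtwisted.

Cut $E$ into a basic slice $E_0$ with slopes $[1,0]$ and a layer $E_1$. The latter consists of three basic slices $[0,\frac12]$, $[\frac12,\frac23]$, $[\frac23,\frac34]$ of the same sign. The solid torus $W'=W\cup E_0$ is a standard neighborhood of a knot $c'$ of which $c$ is a stabilization. Let $F$ be a vertical ruling curve on the middle torus of an invariant collar $I$ of $\partial W'$. We need two facts about $F$.

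\smallskip
{\em (i) The knot $K$ is isotopic in $W'$ to a stabilization of $F$.} Let $D$ be a Legendrian divide on a torus of slope $\infty$ in $E_0$. By (D), both $F$ and the vertical ruling curve on $\partial W$ are single stabilizations of $D$. So $K$ is a threefold stabilization of $D$ that uses both signs, and it is a stabilization of $F$.

\smallskip
{\em (ii) For either sign $\delta$, the knot $S_\delta^3(F)$ can be isotoped into $N(S_\delta^2(c'))$.} This solid torus has slope $\frac23$. Let $F'$ be a vertical ruling curve on its boundary, and $D'$ a vertical divide on a torus between it and $I$. Orient fibers to be homologous to $2c'$, and trivialize so that $\rot(c')=0$. By (D), $F'$ is a threefold stabilization of $D'$ with $\rot(F')=4\delta$, and $F$ is a single stabilization of $D'$ with $\rot(F)=0$. This forces $F'=S_\delta^3(D')$ and $F=S_{-\delta}(D')$. So $S_\delta^3(F)=S_{-\delta}(F')$, which proves (ii).

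\smallskip
By (i) we may assume that $K$ is a core of $N(F)$. It is then enough to find, in
\[Z=(W'\cup E_1)\setminus N(F),\]
a convex torus parallel to $\partial N(F)$ with the surgery slope $\frac27$.

The vertical ruling curves in $I$ meet the dividing set twice. So $I$ is the unit cotangent bundle of an annulus, with $F$ a fiber and $N(F)$ the part over a disk. Hence $I\setminus N(F)$ is the unit cotangent bundle of $\Sigma$, with $T_2=\partial N(F)$ and $T_3=\partial W'$.

Attach to the outer boundary of $E_1$ a standard neighborhood $N$ with meridian of slope $1$. The slopes $\infty,0,\frac12,\frac23,\frac34$ are consecutive longitudes of $N$. So $E_1\cup N$ is a standard neighborhood of a knot $G$ of twisting $-1$ relative to the fibers, and $N=N(S_\delta^3(G))$ for some $\delta$. In other words, $E_1\cup N$ is the unit cotangent bundle of a disk capping off the outer boundary of $\Sigma$, and $G$ is a fiber.

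The capped surface is again an annulus. It follows that $(Z\cup N,G)$ is contactomorphic to $(W',F)$, and that its boundary is $T_2$. By (ii), $Z$ contains a collar of $T_2$ in which all slopes in $[\frac23,0]$ occur, measured on $T_1$. Since $T_3$ has been filled along the slope $1$, the slope $s$ on $T_1$ is the slope $1-s$ on $T_2$. The slope $s=\frac57$ gives the required torus.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{sharp}}

We first show that surgery on our satellites remembers a rigid companion.

\begin{thm}\label{sat}
Let $P$ be $\Wh$ or $Q$, and let $J,J'$ be rigid Legendrian knots. Then $S^3_+(P(J))$ is tight. If it is contactomorphic to $S^3_+(P(J'))$, then, up to orientation, $J'$ is Legendrian isotopic to $J$ or to its Legendrian mirror.
\end{thm}

\begin{proof}
Tightness follows from Theorem~\ref{glue}(1) and Propositions~\ref{wh} and~\ref{Qrigid}.

A rigid knot is non-trivial by (A). If the outermost JSJ piece of its exterior is Seifert fibered, the fiber meets the meridian at most once. The fiber of $B_P$ meets it four or five times. So $B_P$ is a JSJ piece of $S^3_+(P(J))$.

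Every other piece with connected boundary is a knot exterior, and $B_P$ is not. Indeed, in $M(\frac14)$ the singular fibers do not have coprime orders, and in $M(\frac27)$ no slope is adjacent both to the fiber and to the null-homologous slope $\frac{11}{14}$.

A contactomorphism therefore carries $\partial C(J')$ to a torus smoothly isotopic to $\partial C(J)$. Theorem~\ref{glue}(2) now gives a contactomorphism $C(J')\to C(J)$. It preserves meridians \cite{GL}, so by (A) it extends to a contactomorphism of $S^3$ taking $J'$ to $J$. Every contactomorphism of $S^3$ is contact isotopic to the identity or to complex conjugation \cite{El}.
\end{proof}

It remains to find enough rigid knots.

\begin{lem}\label{two}
Let $Z$ be tight, with two convex boundary tori $T_1,T_2$. Suppose an annulus joins essential curves $f_i\subset T_i$, each of geometric intersection number two with the dividing set. Suppose also that, for $i=1,2$, every convex torus parallel to $T_i$ whose dividing set meets $f_i$ at most twice has the slope of $T_i$. Then $Z$ is rigid.
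\end{lem}

\begin{proof}
Take a collar of $T_i$, and apply the Imbalance Principle to annuli running to the other boundary torus. This enlarges the collar until its interior boundary has a dividing set meeting $f_i$ at most twice. That torus has the slope of $T_i$, and so has two dividing curves. The slope $f_i$ does not occur in the enlarged collar, so the collar is trivial.
\end{proof}

Etnyre and Honda \cite{EH4} (see also \cite{ETL}) found solid tori $N_1,N_2\subset S^3$, with core the right-handed trefoil, such that $\partial N_k$ has two dividing curves of slope $\frac1k$ and every thickening of $N_k$ has the same slope. Here $N_1=N(R)$, where $R$ is the trefoil with $\tb=1$.

Let $L_*$ be a ruling curve of slope $\frac23$ on a parallel copy of $\partial N_2$ just inside $N_2$. It is a $(2,3)$-cable of the trefoil, in the notation of \cite{EH4}, and $\tb(L_*)=5$.

\begin{lem}\label{knots}
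The knots $R$ and $L_*$ are rigid. If $J$ is rigid and $H$ is a non-trivial Legendrian knot of maximal $\tb$, then $J\#H$ is rigid.
\end{lem}

\begin{proof}
The exterior of $N_k$ is $M(\frac13)$, with the meridian at slope $1$. Apply Lemma~\ref{thick} to the complement of a collar. The slope cannot change, and it is neither the fiber nor the meridian, so $T$ has type (c). Then $m=6j-1$ and $\sigma_m=\frac{5j-1}{6j-1}$ is in lowest terms. So $T$ has two dividing curves and bounds a trivial collar. Thus $S^3\setminus N_k$ is rigid, and in particular $R$ is rigid.

Next we check Lemma~\ref{two} for the cable space $Z=N_2\setminus N(L_*)$, with the $f_i$ its fibers. By (A), a torus parallel to $\partial N_2$ has slope in $(-\infty,\frac12]$. The only such slope meeting $\frac23$ at most once is $\frac12$.

Now let $T$ be parallel to $\partial N(L_*)$, with dividing set meeting the fiber at most twice. Join $T$ to $\partial N_2$ by a vertical convex annulus. A bypass for $\partial N_2$ would make $\frac23$ occur in $N_2$, so the annulus has two arcs running across it. By (E) we get a torus around the core of $N_2$ whose dividing set meets the fiber twice, so its slope is $\frac12$. The formula in (E) now determines the slope of $T$. This applies to $\partial N(L_*)$ as well, so the two slopes agree. Hence $Z$ is rigid, and $L_*$ is rigid by Theorem~\ref{glue}(3).

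Finally, form $J\#H$ inside $N(J)$. Let $Z=N(J)\setminus N(J\#H)$, with the $f_i$ meridians. Suppose a Legendrian knot $J''$ in a standard neighborhood $N(J')$ is smoothly the core with $H$ tied in it. Re-embedding $N(J')$ as $N(U)$ turns $J''$ into a knot of the type of $H$. Therefore
\[\tb(J'')-\tb(J')\leq\tb(H)+1,\]
and equality holds for $(J'',J')=(J\#H,J)$.

A torus as in Lemma~\ref{two} bounds a standard neighborhood, by (A). This is either some $N(J')\subset N(J)$ containing $J\#H$, with $\tb(J')\leq\tb(J)$, or some $N(J'')\supset N(J\#H)$, with $\tb(J'')\geq\tb(J\#H)$. The displayed inequality forces equality in both cases. So $Z$ is rigid, and Theorem~\ref{glue}(3) applies again.
\end{proof}

By \cite{EH1}, Legendrian torus knots are determined by their classical invariants. The $(2,-(2a+1))$-torus knot has maximal $\tb$ equal to $-4a-2$. This is attained by one knot $H_{a,\rho}$ for each odd rotation number $\rho$ with $|\rho|\leq2a-1$.

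\begin{proof}[Proof of Theorem~\ref{main}]
Being rigid, $L_*$ does not destabilize. By \cite[Theorem~1.9]{EH4}, $\rot(L_*)=\pm2$, and the knot type of $L_*$ has representatives with $\tb=6$ and $\rot=\pm1$. So there is a stabilized knot $L_*'$ with the same classical invariants as $L_*$.

Consider the sums
\[L_*\#H_{a,\rho}\#H_{a+1,\rho'},\]
with one further summand $H_{1,1}$ if $r$ is odd. For large $a$ they have $\tb\leq t-2$, and at least $4n$ pairs $(\rho,\rho')$ give rotation number $r$. For these pairs $\tb\equiv t\pmod2$. Summing with $R$ raises $\tb$ by $2$ and preserves $\rot$. After adding copies of $R$, we thus have $4n$ smoothly isotopic knots with $\tb=t-2$ and $\rot=r$. They are rigid by Lemma~\ref{knots}.

The prime summands of a Legendrian knot are unique up to shifting stabilizations and permuting summands of the same knot type \cite{EH3}. None of our summands destabilizes, so the $4n$ knots are distinct. We can therefore choose $J_1,\ldots,J_n$ among them, no two of which are related by mirroring and reversal of orientation.

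Let $J_0$ be obtained from $J_1$ by replacing $L_*$ with $L_*'$, and set $L_i=Q(J_i)$. The $J_i$ have the same knot type and framing, so the $L_i$ are smoothly isotopic. By Lemma~\ref{Q} they have $\tb=t$ and $\rot=r$. Since $J_0$ is a stabilization, $S^3_+(L_0)$ is overtwisted by Proposition~\ref{ot}. The other surgeries are tight and distinct by Theorem~\ref{sat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
For $i=1,\ldots,n$ let $J_i=R\#H_{n,2i-1}$ and $L_i=\Wh(J_i)$. The $J_i$ are rigid and have different values of $|\rot|$. By Theorem~\ref{sat}, the manifolds $S^3_+(L_i)$ are tight and distinct. The classification of torus knots gives $S_+(J_i)=S_-(J_{i+1})$.

Let $\Wh'$ be the pattern obtained from $\Wh$ by inserting two consecutive crossings between its two strands. We claim that
\[\Wh'(S_\pm(J))=S_+S_-(\Wh(J))\]
for every $J$. Draw the left side with the zigzag of $S_\pm(J)$ between the two new crossings. Each doubled cusp of the zigzag has one crossing, which cancels against the neighboring new crossing by a Legendrian Reidemeister II move. What remains is $\Wh(J)$ with one zigzag of the same shape on each strand. The strands are oppositely oriented, so these are stabilizations of opposite signs. This proves the claim, and so
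\[S_+S_-(L_i)=\Wh'(S_+(J_i))=\Wh'(S_-(J_{i+1}))=S_+S_-(L_{i+1}).\]
The implication in the theorem therefore fails when $a,b\geq1$. When $ab=0$ it is \cite[Theorem~1]{Et}.
\end{proof}

\section{Corollaries and further discussion}

\begin{proof}[Proof of Corollary~\ref{hf}]
By \cite{Go}, whether the contact invariant of $S^3_+(L)$ vanishes depends only on the classical invariants of $L$. In Theorem~\ref{main} it vanishes for $L_0$, hence also for $L_1$.
\end{proof}

In particular, $+1$-contact surgery on a knot in the standard $S^3$ can be tight when $\tb\leq-2$. Conway \cite{Co1} conjectured that this never happens for null-homologous knots, and Onaran \cite{On} found counterexamples to his conjecture in other tight manifolds.

Etnyre also asked whether knots with the same classical invariants are always joined by a chain in which consecutive knots agree after stabilizations of one sign \cite[Question~12]{Et}. Such a chain preserves $S^3_+(L)$, so no two of the knots in Theorem~\ref{main}, or in Theorem~\ref{sharp}, are joined by one.

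\begin{rem}
For an integer $k\geq1$, let $\xi_k^-(L)$ be the $+k$-contact surgery defined using negative stabilizations. By \cite{LS2}, $\xi_k^-(S_-^{k-1}(L))$ is contactomorphic to $S^3_+(L)$. Applying Theorem~\ref{main} with the invariants $(t+k-1,r+k-1)$ shows that it holds with $\xi_k^-$ in place of $+1$-contact surgery.
\end{rem}

Our argument needs an incompressible torus, and it says nothing about fillability. By \cite{CET}, $S^3_+(L)$ is strongly fillable exactly when $L$ bounds a Lagrangian disk in the $4$-ball. We leave two questions open.

\begin{quest}
Is $S^3_+(L)$ determined by the classical invariants when $L$ is hyperbolic?
\end{quest}

\begin{quest}
Do the classical invariants of $L$ determine whether $S^3_+(L)$ is strongly fillable?
\end{quest}

\section{Legendrian surgery and tightness}\label{sec:leg}

\begin{proof}[Proof of Corollary~\ref{leg}]
Let $Y_0$ be the result of $+\frac12$-contact surgery on $U$. It is overtwisted, because the surgery slope $-\frac12$ occurs in $C(U)$. It is also the union of two standard neighborhoods, namely $C(U)$ and the surgery torus.

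Let $P$ be $\Wh$ or $Q$, and place a copy of $P$ in each solid torus. Let $Y_1$ be the result of $+1$-contact surgery on one copy, and $Y_2$ the result on both. Then $Y_2=B_P\cup B_P$ is tight by Theorem~\ref{glue}. Legendrian surgeries on the dual knots turn $Y_2$ into $Y_1$ and $Y_1$ into $Y_0$. One of these two surgeries turns a tight manifold into an overtwisted one.
\end{proof}

This corollary and \cite[Theorem~1.2]{Wa} cannot both be correct. The corollary rests on Theorem~\ref{glue}(1), Lemmas~\ref{thick} and~\ref{crit}, and the rigidity of either one of the two patterns. The hypothesis of Lemma~\ref{crit} was checked for $\Wh$ and for $Q$ by unrelated arguments.

The step of \cite{Wa} that we could not verify is the stabilization case of Corollary~3.7, in the numbering of the arXiv version. There an arc collection $\Gamma$ is assumed to lie in a small neighborhood of a given basis, while a curve system $L$ has its endpoints at the feet of the stabilizing handle. The collection $\Gamma$ comes from Corollary~3.6, whose proof moves endpoints of arcs past points of $\partial L$. We do not see how to return $\Gamma$ to a neighborhood of the basis while keeping $\partial L$ fixed and keeping the overtwisted region proper with respect to $L$.

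\end{document}
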